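\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Products, completion and weight drop]{A product formula and completion invariance for the weight drop of Feynman graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the top weight cohomology of a graph hypersurface complement is multiplicative when the graph is cut along a path on three vertices, and that it does not depend on the choice of decompletion. In $\phi^4$ theory, the triangle splitting of Brown and Yeats is the case where one factor is $K_4$. The same argument proves the completion conjecture for the $c_2$ invariant at every prime power.
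\end{abstract}

\maketitle

\section{Introduction}

The computations of Broadhurst and Kreimer \cite{BK} suggest that a primitive graph $G$ in $\phi^4$ theory with $e_G$ edges typically has a residue of transcendental weight $e_G-3$. Some graphs fall short of this value. Brown and Yeats \cite{BY} detected such a \emph{weight drop} by denominator reduction. They proved, under a reducibility hypothesis, that splitting a triangle into two triangles neither creates nor destroys a weight drop.

Denominator reduction cannot always be carried to the end, and two invariants of the hypersurface $X_G=\{\Psi_G=0\}\subset\PP^{e_G-1}$ have since taken over its role. The first is the Hodge structure
\[
T(G)=\big(\gr^W_{2e_G-6}H^{e_G-1}(\PP^{e_G-1}\backslash X_G)\big)(e_G-3).
\]
Brown and Doryn \cite{BD} showed that no higher weights occur, and that a weight drop in the denominator reduction forces $T(G)=0$. We say that $G$ has a \emph{Hodge weight drop} if $T(G)=0$. The second is the $c_2$ invariant \cite{SFq,BS}: for a prime power $q$, the number of zeros of $\Psi_G$ in $\F_q^{e_G}$ is $q^2c_2^{(q)}(G)$ modulo $q^3$.

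Our main result shows that triangle splitting is the first case of a product formula. Suppose that a path $a\,o\,b$ separates $G$ into two sides. Let $G_1$ and $G_2$ be obtained by adjoining the triangle $oab$ to each side, and suppose that all three graphs are log-divergent. Then (Theorem \ref{product})
\begin{equation}\label{introprod}
T(G)\cong T(G_1)\otimes T(G_2),\qquad c_2^{(q)}(G)\equiv-c_2^{(q)}(G_1)\,c_2^{(q)}(G_2)\mod q .
\end{equation}
Thus $G$ has a Hodge weight drop exactly when one of its factors does, and every $G_1$ with $T(G_1)\neq0$ defines a weight-preserving operation $G_2\mapsto G$. No reducibility or valency hypothesis is needed.

Our second result is that, for any two vertices $u,v$ of a 4-regular graph $\Gamma$ on at least five vertices (Theorem \ref{completion}),
\begin{equation}\label{introcomp}
T(\Gamma\backslash u)\cong T(\Gamma\backslash v),\qquad c_2^{(q)}(\Gamma\backslash u)\equiv c_2^{(q)}(\Gamma\backslash v)\mod q .
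\end{equation}
Together with the case $G_1=K_4$ of \eqref{introprod}, this gives every triangle splitting in $\phi^4$ theory. Both results hold for a single finer invariant $c(G)$, which also records the leading Hodge-graded piece in every cohomological degree. For $c_2$ at all prime powers we prove in addition the twist identity, and invariance under reflection in a separating 4-cycle.

The invariance of weight drop under completion was raised in \cite[\S4.7]{BY}, and the congruence in \eqref{introcomp} is Conjecture 4 of Brown and Schnetz \cite{BS}. It was proved for $q=2$ by Yeats and by Hu and Yeats \cite{Y,HY}. Panzer and Yeats \cite{PY} proved it, and the twist identity, for $q$ prime. They leave prime powers open, and announce work in progress with Brown on determining these from the Martin sequence. The relation of Esipova and Yeats \cite{EY} between $p$ and $p^s$ holds only modulo $p$. Our method is independent of these works, and I know of no earlier proof of either half of \eqref{introcomp} in full, or of \eqref{introprod}. The closest precedents for \eqref{introprod} are the versions of triangle splitting for $c_2$ in \cite{BS,HSSY} and the operations on 3-vertex cuts in \cite[\S4.6]{BY}, which are computed one subgraph at a time.

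\begin{remark}
As in \cite{BD}, weights here are those of the hypersurface complement. We make no claim about the transcendence of the residue itself. For weight drop in the original sense of \cite{BY}, see Corollary \ref{drop}.
\end{remark}

\subsection{Outline}
In \S\ref{sectpos} we pass from the graph polynomial to configurations of points in a split quadratic space of dimension four. The use of the split form, which makes each propagator bilinear, is taken from Brown, Schnetz and Yeats \cite{BSY}. In \S\ref{sectprod} we show that totally isotropic configurations of a vertex cut can be discarded, and deduce the product formula.

In \S\ref{sectcomp} we prove completion invariance. For residues this comes from conformal symmetry \cite{Scensus}, and we likewise compactify position space to a quadric in $\PP^5$. The points at infinity have measure zero in an integral, but they do contribute to cohomology and to point counts. The main step is to bound their contribution. In \S\ref{sectops} we derive the operations in $\phi^4$ theory and construct families of examples.

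\subsection{Background}
Graphs may have multiple edges, but no self-loops except in contractions. We call $G$ \emph{log-divergent} if it has $v_G\geq4$ vertices and $e_G=2v_G-2$ edges. Write
\[
\Psi_G=\sum_{T}\prod_{e\notin T}\alpha_e,\qquad Y_G=\{\Psi_G\neq0\}\subset\A^{e_G},
\]
where $T$ runs over spanning trees. Varieties are reduced. A stratification is a finite filtration by closed subvarieties. We work in two settings at once.

\begin{definition}
(K) Let $k$ be any field, $\LL=[\A^1]$ and $\eps=-1$. Let $[X]$ be the class of $X$ in the image $\mathcal R$ of the Grothendieck ring $K_0(\mathrm{Var}_k)$ in $K_0(\mathrm{Var}_k)[\LL^{-1}]$. Congruences modulo $\LL^r$ are taken in $\mathcal R$.

(H) Let $k=\mathbb C$ and let $[X]$ be the graded mixed Hodge structure $H^*_c(X,\Q)$. Products are tensor products, $\LL$ is $\Q(-1)$ in degree $2$, and $\eps$ is $\Q(0)$ in degree $1$. A congruence modulo $\LL^r$ is an isomorphism, in each degree, modulo the Serre subcategory of mixed Hodge structures all of whose types $(i,j)$ have $i,j\geq r$.

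In either setting, $X$ is \emph{$r$-divisible} if $[X]\equiv0\bmod\LL^r$.
\end{definition}

Statements hold in both settings unless one is specified. One may cancel $\eps$ from a congruence, and one may cancel $\LL$ on lowering the modulus by one. For $k=\F_q$, counting points is a homomorphism $\mathcal R\to\mathbb Z$ which sends $\LL$ to $q$.

\begin{lemma}\label{rules}
Let $Z\subset X$ be closed, with complement $U$.
\begin{enumerate}
\item If $Z$, $U$ or $X$ is $r$-divisible, then respectively $[X]\equiv[U]$, $[X]\equiv[Z]$ or $[U]\equiv\eps[Z]$ modulo $\LL^r$.
\item The product of an $r$-divisible and an $s$-divisible variety is $(r+s)$-divisible. A vector bundle of rank $j$ over $X$ has class $\LL^j[X]$.
\item The frame bundle of a rank two bundle on $X$ has class $\LL\eps^2[X]$ modulo $\LL^2$. Also $[\Gm]\equiv\eps\bmod\LL$, and $\GL_r$ is $\binom r2$-divisible.
\item Let $X'\to X$ be proper, an isomorphism over $U$, and the projectivisation of a rank two bundle over $Z$. If $X'$ is $r$-divisible and $Z$ is $(r-1)$-divisible, then $X$ is $r$-divisible.
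\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1), (2) and (4) are immediate in (K). In (H), parts (1) and (2) follow from the localisation sequence, the K\"unneth formula, homotopy invariance, and the fact that $H_c^*$ has only types $i,j\geq0$; see \cite{PS}. For (4), pull-back to the $\PP^1$-bundle over $Z$ is injective with cokernel $\LL[Z]$, so the five lemma gives $[X']\equiv[X]\bmod\LL^r$. For (3), choose a frame one vector at a time. The $i$th vector ranges over a vector bundle minus a subbundle of rank $i-1$, and we apply (1) and (2).
\end{proof}

In particular, $r$-divisible strata can be discarded modulo $\LL^r$. Say that a subvariety $X\subset B\times\A^m$ has \emph{$j$ free directions} if, over each stratum of some stratification of $B$, it is stable under translation by a subbundle of $\A^m$ of rank at least $j$. For instance, if the coordinates of $\A^m$ enter the definition of $X$ only through $l$ linear forms with coefficients on $B$, there are $m-l$ free directions.

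\begin{lemma}\label{count}
If $X\subset B\times\A^m$ has $j$ free directions, it is $j$-divisible. Suppose also that $B$ maps to the space of $r\times n$ matrices of rank $r$, and that $\GL_r$ acts on $X$ so that the resulting map from $X$ is equivariant. Then $X$ is $\big(j+\binom r2\big)$-divisible.
\end{lemma}

\begin{proof}
Refine the stratification until the subbundles are trivial and have complements. Each stratum of $X$ then has a factor $\A^j$. For the second claim, stratify by the pivot columns of the matrix. Each stratum is $\GL_r\times X'$, where $X'$ is its part on which the matrix is in reduced echelon form, and $X'$ still has $j$ free directions.
\end{proof}

\section{Position space}\label{sectpos}

Let $M$ be the space of $2\times2$ matrices $x=(y,z)$ with columns $y,z$. It carries the quadratic form $Q=\det$, with polar form
\[
\ip{x}{x'}=\det(y,z')+\det(y',z).
\]
We use three kinds of isometry: the action $(y,z)\mapsto(gy,gz/\det g)$ of $\GL_2$, right multiplication by $\mathrm{SL}_2$, and transposition.

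\subsection{Linear forms}
Let $W$ be a vector space of dimension $h$ with linear forms $\ell_1,\dots,\ell_N$. Let $Y(W)\subset\A^N$ be the set of $\alpha$ for which $B_\alpha=\sum\alpha_e\,\ell_e\otimes\ell_e$ is nondegenerate, and put
\[
P(W)=\{x\in W\otimes M:\ Q(\ell_e(x))=0\text{ for all }e\}.
\]
For a subspace $K\subset W$, let $K*W$ be the image of the map $K\otimes W\to k^N$ sending $w\otimes w'$ to $(\ell_e(w)\ell_e(w'))_e$. This map kills the alternating tensors in $K\otimes K$. Hence $\dim K*W\leq h$ if $\dim K\leq1$, and $\dim K*W\leq2h-1$ if $\dim K=2$. Let $R(W)\subset\mathrm{Gr}(2,W)$ be the open set where the last bound is attained.

\begin{prop}\label{linear}
Suppose that $N\geq h+3$. If $N>2h$, then $Y(W)$ is $3$-divisible. If $N=2h$, then
\[
[Y(W)]\equiv\LL^2\eps^2[R(W)]\equiv[P(W)]\mod\LL^3.
\]
\end{prop}

\begin{proof}
Let $I$ be the variety of pairs $(\alpha,\varphi)$, where $\varphi:k^3\to W$ is a linear map into the radical of $B_\alpha$. The part of $I$ where $B_\alpha$ is degenerate has three free directions, so $[I]\equiv[Y(W)]\bmod\LL^3$.

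Now stratify $I$ by the rank of $\varphi$. If $\varphi$ has image $K$, then $\alpha$ ranges over the annihilator of $K*W$. In rank at most one there are $N-h\geq3$ free directions. In rank three, Lemma \ref{count} applies to $\GL_3$. These strata are therefore $3$-divisible.

In rank two, $\ker\varphi$ is a point of $\PP^2$. Over the cell $\A^i\subset\PP^2$ we obtain $\A^i\times I_2$, where $I_2$ consists of the pairs $(\alpha,y)$ such that $y\in W^2$ spans a plane $K$ and $\alpha$ annihilates $K*W$. It has $N-2h+1$ free directions and an action of $\GL_2$, which proves the first claim. If $N=2h$, then $I_2$ is $2$-divisible, so only $i=0$ contributes. The part of $I_2$ with $K\notin R(W)$ has two free directions and is $3$-divisible. The rest is a line bundle over the frame bundle of $R(W)$, and Lemma \ref{rules} gives the first congruence.

Write a point of $P(W)$ as $(y,z)\in W^2\times W^2$, and let $K$ be the span of $y$. The equations are linear in $z$, with a solution space of dimension $2h-\dim K*W$. If $\dim K\leq1$, this is at least $h\geq3$. The part with $\dim K=2$ is treated exactly as $I_2$ was.
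\end{proof}

\subsection{The invariant $c(G)$}
For a graph $G$, let $W_G$ be the space of functions on the vertices modulo constants, and let $\ell_e$ be the difference of the values at the ends of $e$. By the matrix-tree theorem, $Y(W_G)$ is the locus where $\sum_T\prod_{e\in T}\alpha_e\neq0$. If $G$ is connected, then $Y_G=Y(H_1(G,k))$, the forms being the coefficients of the edges \cite[\S2]{BEK}.

\begin{prop}\label{dual}
If $G$ is log-divergent, then $[Y_G]\equiv[Y(W_G)]\bmod\LL^3$.
\end{prop}

\begin{proof}
If $G$ is disconnected, both varieties are empty. Otherwise $H_1(G,k)$ and $W_G$ have the same dimension $h=e_G/2\geq3$. Let $\overline Y\subset(\PP^1)^{e_G}$ be the locus where
\[
\sum_T\prod_{e\notin T}\alpha_e\prod_{e\in T}\beta_e\neq0,
\]
with $(\alpha_e:\beta_e)$ the coordinates on the factor $e$. Stratify it by $J=\{e:\beta_e=0\}$. The stratum for $J$ is $Y_{G\backslash J}$. If nonempty, it comes from $2h-|J|$ forms on a space of dimension $h-|J|$, so it is $3$-divisible for $J\neq\emptyset$ by Proposition \ref{linear}. Thus $[\overline Y]\equiv[Y_G]$.

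Stratify instead by $J=\{e:\alpha_e=0\}$. The stratum is empty if $J$ contains a cycle, and otherwise is $Y(W_{G/J})$, with the same two dimensions as before. Thus $[\overline Y]\equiv[Y(W_G)]$.
\end{proof}

For point counts, Proposition \ref{dual} was conjectured in \cite{SFq}. Doryn \cite{D1,D2} proved it, and the comparison with position space, under an additional hypothesis on the minors of $G$.

\begin{definition}
For log-divergent $G$, the two propositions show that $Y_G$ is $2$-divisible. Define $c(G)$ modulo $\LL$ by
\[
[Y_G]\equiv\LL^2\eps^{e_G-4}\,c(G)\mod\LL^3 .
\]
\end{definition}

Equalities between these invariants are understood modulo $\LL$. Over $\F_q$, the point count of $c(G)$ is $-c_2^{(q)}(G)$ modulo $q$. Proposition \ref{dual} shows that planar duals have the same invariant.

\begin{remark}
A point of $\mathrm{Gr}(2,W_G)$ is a non-collinear placement of the vertices in the plane, up to affine maps, and $\dim K*W_G$ is the rank of its rigidity matrix \cite{WW}. So $-c_2^{(q)}(G)$ counts, modulo $q$, the infinitesimally rigid plane frameworks on $G$ over $\F_q$ up to affine equivalence.
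\end{remark}

\begin{lemma}\label{hodge}
In setting {\rm(H)}, $c(G)$ vanishes in negative degrees, and $T(G)$ is dual to $\gr^W_0$ of its part of degree zero.
\end{lemma}

\begin{proof}
The part of degree $i$ is $H_c^{e_G+i}(Y_G)(2)$, which vanishes for $i<0$ because $Y_G$ is smooth and affine. Now $Y_G$ is the complement of the zero section in a line bundle over $U=\PP^{e_G-1}\backslash X_G$. If $U$ is $r$-divisible with $r\leq1$, then $Y_G$ and this bundle are $(r+1)$-divisible, and hence so is $U$. Therefore $U$ is $2$-divisible, the bundle is $3$-divisible, and $[Y_G]\equiv\eps[U]\bmod\LL^3$. Take $\gr^W_4$ and apply Poincar\'e duality on $U$.
\end{proof}

\subsection{Null and non-null edges}
For a set $J$ of edges of $G$, let $P(G,J)\subset W_G\otimes M$ be the variety of placements $(x_v)$, up to translation, such that $Q(x_u-x_v)$ is non-zero on the edges $uv$ in $J$ and zero on the other edges. Thus $P(G,\emptyset)=P(W_G)$.

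\begin{lemma}\label{few}
If $v_G\geq4$ and $e_G\leq2v_G-3$, then every $P(G,J)$ is $3$-divisible.
\end{lemma}

\begin{proof}
For $e\in J$ there is a decomposition into an open and a closed part
\begin{equation}\label{flip}
P(G\backslash e,J\backslash e)=P(G,J)\sqcup P(G,J\backslash e).
\end{equation}
By induction we may assume that $J=\emptyset$. Put $h=v_G-1$. The claim is clear if there are no edges, so choose an edge $e$ and write $x_e=\ell_e(x)$. Let $P'$ consist of the pairs $(x,\lambda)\in P(W_G)\times\PP^1$ with $x_e\lambda=0$. Using right multiplication, $P'$ is stratified by $P_0$ and $\A^1\times P_0$, where $P_0\subset P(W_G)$ is defined by $y_e=0$.

On $P_0$ the equation of $e$ is vacuous, so the $2h$ coordinates of $z$ satisfy at most $2h-2$ linear equations. Where $y$ has rank two, Lemma \ref{count} applies with $j=r=2$. Elsewhere there are $h\geq3$ free directions. Hence $P'$ is $3$-divisible.

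The map $P'\to P(W_G)$ is an isomorphism away from $\{x_e=0\}=P(\ker\ell_e)$, where it is a trivial $\PP^1$-bundle. This locus is $2$-divisible: in rank two there is one free direction and an action of $\GL_2$, and in lower rank there are $h-1\geq2$ free directions. Apply Lemma \ref{rules}(4).
\end{proof}

\begin{cor}\label{marked}
If $G$ is log-divergent, then
\[
[P(G,J)]\equiv\LL^2\eps^{e_G-4+|J|}\,c(G)\mod\LL^3.
\]
In particular, $c(G)=0$ if $G$ has a double edge.
\end{cor}

\begin{proof}
The case $J=\emptyset$ follows from Propositions \ref{linear} and \ref{dual}. The left side of \eqref{flip} is $3$-divisible, so each edge of $J$ contributes a factor $\eps$. If $J$ contains just one of two parallel edges, then $P(G,J)$ is empty.
\end{proof}

\section{The product formula}\label{sectprod}

If the vertices of a cut span a totally isotropic subspace, the two sides can be moved independently by unipotent isometries. This yields an extra factor of $\LL$.

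\begin{lemma}\label{cut}
Let $V=S\sqcup V_1\sqcup V_2$ be a finite set with all three parts nonempty, and let $B$ be an affine space. Let $X\subset B\times M^V$ be defined by the following conditions:
\begin{itemize}
\item the $x_s$, for $s\in S$, span a totally isotropic subspace;
\item any polynomial equations and inequations in the coordinates of $B$, the $Q(x_v)$, and those $\ip{x_v}{x_w}$ for which $\{v,w\}$ does not meet both $V_1$ and $V_2$.
\end{itemize}
Then $X$ is $3$-divisible.
\end{lemma}

\begin{proof}
A linear space of singular $2\times2$ matrices has a common kernel vector on the right or on the left. So $X$ is the union of two closed subvarieties $X_+$ and $X_-$, exchanged by transposition. Their intersection $X_0$ is the locus where the $x_s$ span at most a line. By Lemma \ref{rules}(1) it suffices to treat $X_*=X_+$ and $X_*=X_0$.

First observe that on the locus where $y_s=0$ for all $s\in S$, each side $V_i$ supplies a free direction. If some $y_v$ with $v\in V_i$ is non-zero, use the translation $z_v\mapsto z_v+ty_v$ for all $v\in V_i$. Otherwise use any translation of these $z_v$. In both cases the quantities in the statement are unchanged. In particular, the locus where all $x_s$ vanish is $2$-divisible.

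Adjoin a common kernel vector $\lambda\in\PP^1$ of the $x_s$, as in the proof of Lemma \ref{few}. By Lemma \ref{rules}(4), it remains to show that the part of $X_*$ where all $y_s$ vanish is $3$-divisible. Where the $y_v$ span $k^2$, this follows from Lemma \ref{count} with $j=r=2$.

Elsewhere the $y_v$ lie in a line $L\subset k^2$, which we choose arbitrarily if they all vanish. The quantities in the statement then depend on the $z_v$ only modulo $L$. Fix these classes. The lifts of the $z_v$ with $v\notin S$ give at least two free directions. The lifts of $(z_s)_{s\in S}$ give at least one more: they are unconstrained, except on $X_0$ when some class is non-zero, in which case they form an affine line.
\end{proof}

Let $G$ have vertex set $\{o,a,b\}\sqcup V_1\sqcup V_2$, with $V_1,V_2$ nonempty. Suppose that its edge set is $\{oa,ob\}\sqcup E_1\sqcup E_2$, where the edges of $E_i$ have both ends in $V_i\cup\{o,a,b\}$. Let $G_i$ be the graph on $V_i\cup\{o,a,b\}$ with edges $E_i\sqcup\{oa,ob,ab\}$.

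\begin{thm}\label{product}
Let $G$ be log-divergent. If $G_1$ and $G_2$ are log-divergent, then
\[
c(G)=c(G_1)\,c(G_2).
\]
Otherwise $c(G)=0$.
\end{thm}

\begin{proof}
Normalise $x_o=0$ in $P(G,\emptyset)$, so that $x_a$ and $x_b$ are singular. On the closed subset $Q(x_a-x_b)=0$ they span a totally isotropic subspace. This subset is $3$-divisible by Lemma \ref{cut} with $S=\{a,b\}$.

On its complement, $x_a$ and $x_b$ have rank one, distinct images and distinct kernels. Writing $E_{11},E_{22}$ for the diagonal matrix units, we have uniquely
\[
x_a=g\,t\,E_{11}\,g'^{\,T},\qquad x_b=g\,t\,E_{22}\,g'^{\,T},
\]
where $t$ is an invertible diagonal matrix and $g,g'$ lie in the following set of representatives for $\GL_2$ modulo its diagonal torus:
\[
\left\{\begin{pmatrix}1&s\\0&1\end{pmatrix}\right\}\sqcup
\left\{\begin{pmatrix}r&1+rs\\1&s\end{pmatrix}\right\}\cong\A^1\sqcup\A^2 .
\]
Let $F_i\subset M^{V_i}$ be the variety of placements which make the edges of $E_i$ null when $(x_o,x_a,x_b)=(0,E_{11},E_{22})$. The map $x\mapsto gtxg'^{\,T}$ multiplies $Q$ by a unit. So the complement is stratified by the varieties $\A^{j+j'}\times\Gm^2\times F_1\times F_2$ with $j,j'\in\{1,2\}$. Only $j=j'=1$ survives modulo $\LL^3$, and
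\[
[P(G,\emptyset)]\equiv\LL^2\eps^2[F_1][F_2]\mod\LL^3 .
\]
The same stratification gives
\[
[P(G_i,\{ab\})]\equiv\LL^2\eps^2[F_i]\mod\LL^3 .
\]

Note that $e_{G_1}+e_{G_2}=e_G+4=(2v_{G_1}-2)+(2v_{G_2}-2)$. If the $G_i$ are not both log-divergent, then one of them satisfies the hypothesis of Lemma \ref{few}. Its $F_i$ is then $1$-divisible, and $c(G)=0$. If both are log-divergent, Corollary \ref{marked} gives
\begin{equation}\label{fibre}
[F_i]\equiv\eps^{e_{G_i}-5}c(G_i),\qquad [F_1][F_2]\equiv\eps^{e_G-6}c(G)\mod\LL,
\end{equation}
and the powers of $\eps$ match.
\end{proof}

\begin{example}\label{K4}
For $G_1=K_4$, the equations of $F_1$ are $x_{11}=x_{22}=x_{12}x_{21}=0$. Thus $F_1=\A^1\sqcup\Gm$, and \eqref{fibre} gives $c(K_4)=1$.
\end{example}

\begin{cor}\label{drop}
If $G,G_1,G_2$ are log-divergent, then \eqref{introprod} holds. If they are also connected and denominator reducible, then $G$ has a weight drop in the sense of \cite{BY} if and only if $G_1$ or $G_2$ has one.
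\end{cor}

\begin{proof}
The first claim follows from Lemma \ref{hodge} in setting (H), and from counting points in setting (K). For the second, let $H$ be a connected log-divergent graph with reduced denominators $D_n$. By \cite[Theorem 29]{BS}, for $5\leq n<e_H$ the invariant $c_2^{(q)}(H)$ is congruent to $(-1)^n$ times the number of zeros of $D_n$ in $\F_q^{e_H-n}$. The last denominator $D_{e_H-1}$ is an integer multiple of the remaining variable, and vanishes exactly when $H$ has a weight drop. So $c_2^{(p)}(H)$ is $0$ for all primes $p$ if $H$ has a weight drop, and is $-1$ for almost all $p$ if it does not.
\end{proof}

\section{Completion}\label{sectcomp}

Equip $k^6$ with the split form $Q(\xi)=y\cdot z$, where now $\xi=(y,z)\in k^3\oplus k^3$, and write $\ip{\ }{\ }$ for its polar form. The group $\GL_3$ acts by the isometries $(y,z)\mapsto(gy,g^{-T}z)$.

We recall the Klein correspondence. Null lines in $k^6$ correspond to lines in $\PP^3$, and orthogonal null lines to lines which meet. One of the two families of maximal isotropic subspaces, which we take to contain $\Lambda_0=\{y=0\}$, corresponds to the points of $\PP^3$. A null line lies in a member of this family when the corresponding line passes through the corresponding point. Both this $\PP^3$ and the quadric of null lines are stratified by Schubert cells, each swept out simply transitively by a unipotent group of isometries.

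\begin{lemma}\label{gram}
Let $X\subset(k^6)^m$ be defined by equations and inequations in the $Q(\xi_v)$ and $\ip{\xi_v}{\xi_w}$, and possibly by the vanishing of some $y_v$. The part of $X$ where the $y_v$ span a space of dimension $r$ is $\big((3-r)m+r(r-1)\big)$-divisible.
\end{lemma}

\begin{proof}
Using $\GL_3$ over the cells of $\mathrm{Gr}(r,3)$, we may assume that the span is $k^r\oplus0$. The conditions are invariant under $z_v\mapsto z_v+Ay_v+w_v$, where $A$ is an alternating $r\times r$ matrix and the $w_v\in0\oplus k^{3-r}$ are arbitrary. This gives $(3-r)m+\binom r2$ free directions. Apply Lemma \ref{count} to $\GL_r$.
\end{proof}

Let $\Gamma$ be a 4-regular graph with $n\geq5$ vertices, so that each $\Gamma\backslash u$ is log-divergent. Let $Z(\Gamma)\subset(k^6)^n$ be defined by
\[
Q(\xi_v)=0\ \text{ for all vertices }v,\qquad\ip{\xi_v}{\xi_w}\neq0\ \text{ for all edges }vw .
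\]
These conditions force $\xi_v\neq0$, and they single out no vertex.

\begin{prop}\label{infinity}
Let $u\neq s$ be vertices. Let $X\subset Z(\Gamma)$ be defined by $\ip{\xi_u}{\xi_s}=0$, together with any further conditions of the form $\ip{\xi_u}{\xi_v}=0$ or $\ip{\xi_u}{\xi_v}\neq0$. Then $X$ is $7$-divisible.
\end{prop}

\begin{proof}
We may assume that $u$ and $s$ are not adjacent, since otherwise $X$ is empty. Let $X'\subset X\times\PP^3$ consist of the pairs $(\xi,\Lambda)$ with $\xi_u,\xi_s\in\Lambda$. Two distinct lines which meet have exactly one common point. So $X'\to X$ is an isomorphism away from the locus where $\xi_s$ is proportional to $\xi_u$, and over that locus it is the tautological $\PP^1$-bundle. That locus is $\Gm$ times a variety as in Lemma \ref{gram} with $m=n-1\geq4$, so it is $6$-divisible.

By Lemma \ref{rules}(4) it suffices to show that $X'$ is $7$-divisible. It is a product over each cell of $\PP^3$, so we need only consider its fibre over $\Lambda_0$. This is the part of $X$ where $y_u=y_s=0$. Where the $y_v$ do not span $k^3$, it is $(n+2)$-divisible by Lemma \ref{gram}, and $n+2\geq7$.

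Suppose that the $y_v$ span $k^3$, and consider the $3n-6$ coordinates of the $z_v$ with $v\neq u,s$. They do not occur in $\ip{\xi_u}{\xi_v}=z_u\cdot y_v$ or in $\ip{\xi_s}{\xi_v}=z_s\cdot y_v$. They occur linearly in the $n-2$ quantities $Q(\xi_v)$, and in the pairings along the $2n-8$ edges which avoid $u$ and $s$. These are $3n-10$ linear forms, so there are four free directions. Lemma \ref{count} with $j=4$ and $r=3$ completes the proof.
\end{proof}

\begin{thm}\label{completion}
For every vertex $u$ of $\Gamma$,
\begin{equation}\label{Zc}
[Z(\Gamma)]\equiv\LL^6\eps^{5n-12}\,c(\Gamma\backslash u)\mod\LL^7 .
\end{equation}
Hence $c(\Gamma\backslash u)$ does not depend on $u$, and \eqref{introcomp} holds for all prime powers $q$.
\end{thm}

\begin{proof}
Let $Z_u\subset Z(\Gamma)$ be the open set where $\ip{\xi_u}{\xi_v}\neq0$ for all $v\neq u$. Order the vertices, and stratify the complement by the first $s\neq u$ with $\ip{\xi_u}{\xi_s}=0$. Proposition \ref{infinity} shows that $[Z(\Gamma)]\equiv[Z_u]\bmod\LL^7$.

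Write $k^6$ as the orthogonal sum of $M$ and a plane spanned by null vectors $\eta_0,\eta_\infty$ with $\ip{\eta_0}{\eta_\infty}=1$. The null vectors whose pairing with $\eta_\infty$ is $1$ are
\[
\eta(x)=\eta_0+x-Q(x)\eta_\infty\quad(x\in M),\qquad\text{and}\quad\ip{\eta(x)}{\eta(x')}=-Q(x-x').
\]
Suppose that the line of $\xi_u$ lies in a cell $\A^i$ of the quadric. Move it to the line of $\eta_\infty$, and rescale the $n$ vectors so that $\xi_u=\eta_\infty$ and $\xi_v=\eta(x_v)$. This identifies the corresponding stratum of $Z_u$ with
\[
\A^i\times\Gm^n\times\A^4\times P(\Gamma\backslash u,E),
\]
where $\A^4$ accounts for translations and $E$ is the set of all $2n-4$ edges of $\Gamma\backslash u$. By Corollary \ref{marked}, the last factor has class $\LL^2\eps^{4n-12}c(\Gamma\backslash u)$ modulo $\LL^3$. Only the unique cell with $i=0$ survives modulo $\LL^7$, which gives \eqref{Zc}.
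\end{proof}

For a 4-regular graph we now write $c(\Gamma)$ for $c(\Gamma\backslash u)$.

\section{Weight-preserving operations}\label{sectops}

\subsection{Splitting and gluing triangles}
We first recover the operation of \cite[\S4.4]{BY} in $\phi^4$ theory, for every choice of decompletions.

\begin{cor}\label{split}
Let $\Gamma$ be 4-regular with at least six vertices. Suppose that $v$ has four distinct neighbours $o,a,b,w$, and that $oa$ and $ob$ are edges. Let $\Gamma'$ be obtained by deleting $v$ and adding edges $ab$ and $ow$. Then $c(\Gamma)=c(\Gamma')$.
\end{cor}

\begin{proof}
Apply Theorem \ref{product} to $\Gamma\backslash w$ with $V_1=\{v\}$. The factors are $K_4$ and $\Gamma'\backslash w$, and $c(K_4)=1$ by Example \ref{K4}.
\end{proof}

One says that $\Gamma$ is obtained from $\Gamma'$ by splitting the triangle $oab$. Now let $\Gamma_1$ and $\Gamma_2$ be simple 4-regular graphs, and split a triangle in each to obtain $\Gamma_1^+$ and $\Gamma_2^+$. Label the two new triangles $oab$, $oaw$ in $\Gamma_1^+$, and $oab$, $obw$ in $\Gamma_2^+$. Delete the five edges of these triangles from each graph, identify the vertices with equal labels, and put back $oa$ and $ob$. The result is 4-regular. We denote it by $\Gamma_1*\Gamma_2$, although it depends on the choices.

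A log-divergent graph is primitive if and only if $\delta(U)=2|U|-e(U)$ is at least $3$ for every proper set $U$ of two or more vertices, where $e(U)$ counts the edges within $U$. A 4-regular graph is called primitive if one, and hence each, of its decompletions is primitive \cite{Scensus}.

\begin{cor}\label{glue}
We have $c(\Gamma_1*\Gamma_2)=c(\Gamma_1)c(\Gamma_2)$. If both $\Gamma_i$ are primitive, so is $\Gamma_1*\Gamma_2$. If neither has two triangles sharing an edge, the same is true of $\Gamma_1*\Gamma_2$.
\end{cor}

\begin{proof}
The factors of $(\Gamma_1*\Gamma_2)\backslash w$ in Theorem \ref{product} are the $\Gamma_i^+\backslash w$, and $c(\Gamma_i^+)=c(\Gamma_i)$.

For the second claim it suffices to show that $G$ is primitive in Theorem \ref{product} whenever $G_1$ and $G_2$ are. This applies first to the two splittings and then to the gluing. Let $U$ be a proper set of at least two vertices of $G$, put $U_i=U\cap V(G_i)$, and let $j=|U\cap\{o,a,b\}|$. Counting vertices and edges gives
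\[
\delta_G(U)\geq\delta_{G_1}(U_1)+\delta_{G_2}(U_2)-d_j,\qquad(d_0,d_1,d_2,d_3)=(0,2,3,2).
\]
Here $\delta_{G_i}(U_i)$ is $0$ for the empty set, $2$ for a single vertex or all of $V(G_i)$, and at least $3$ otherwise. For $j=2$ both terms are at least $3$. For $j=1$ or $3$, one is at least $3$ and the other at least $2$. For $j=0$, one is at least $3$ or both equal $2$. So $\delta_G(U)\geq3$.

Finally, a triangle of $\Gamma_1*\Gamma_2$ through $oa$ or $ob$ would come from a double edge of some $\Gamma_i$, or from a second triangle on an edge of the chosen one. Any other triangle has all its edges on one side, and is a triangle of that $\Gamma_i$.
\end{proof}

\subsection{Reflections and twists}
In this subsection we work in setting (K). We use the fact that two varieties over a common base have the same class if their fibres are isomorphic over the residue field of each point of the base. This follows by spreading out and noetherian induction.

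Consider a graph with vertex set $S\sqcup V_1\sqcup V_2$, where $|S|=4$ and $V_1,V_2$ are nonempty. Suppose that its edge set is $E_1\sqcup E_2$, where the edges of $E_i$ have both ends in $S\cup V_i$. Given a permutation $\sigma$ of $S$, we \emph{reattach by $\sigma$} by applying it to the ends in $S$ of the edges of $E_1$.

\begin{thm}\label{reflect}
Let $G$ be log-divergent, with $S=\{o,a,o',b\}$, and suppose that $E_2$ contains the edges $oa$, $ao'$, $o'b$, $bo$. Let $G'$ be obtained by reattaching by $(a\,b)$. Then $c(G)=c(G')$ in setting {\rm(K)}.
\end{thm}

\begin{proof}
Normalise $x_o=0$ and write $p=x_{o'}$. We compare $P(G,\emptyset)$ and $P(G',\emptyset)$ over the triples $(x_a,x_b,p)$, which satisfy
\[
Q(x_a)=Q(x_b)=0,\qquad\ip{x_a}{p}=\ip{x_b}{p}=Q(p).
\]
Where $Q(x_a-x_b)=Q(p)=0$ the triple is totally isotropic, and both varieties are $3$-divisible by Lemma \ref{cut}. Elsewhere it suffices to find an isometry which fixes $p$ and exchanges $x_a$ and $x_b$, since applying it to the vertices of $V_1$ identifies the fibres.

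Write $s_d(x)=x-\ip{x}{d}d/Q(d)$. If $Q(x_a-x_b)\neq0$, take $s_{x_a-x_b}$. Otherwise put $f=x_a+x_b-p$. Then $\ip{f}{p}=0$ and $Q(f)=\ip{f}{x_a}=\ip{f}{x_b}=-Q(p)\neq0$, so $-s_fs_p$ has the required property.
\end{proof}

Under different hypotheses, Schnetz \cite{S5} has shown that a reflection of this shape preserves the residue. The next operation is his twist \cite{Scensus}.

\begin{thm}\label{twist}
Let $\Gamma$ be 4-regular, with $S=\{1,2,3,4\}$, and let $\Gamma'$ be obtained by reattaching by $(12)(34)$. If $\Gamma'$ is 4-regular, then $c(\Gamma)=c(\Gamma')$ in setting {\rm(K)}.
\end{thm}

\begin{proof}
Put $\gamma_{ij}=\ip{\xi_i}{\xi_j}$, let $\chi_{ij}$ be the indicator function of $\gamma_{ij}=0$, and set
\[
\theta=(1-\chi_{13}-\chi_{24})(1-\chi_{14}-\chi_{23}).
\]
Up to sign, each term in the expansion of $\theta-1$ is the indicator function of a set covered by Proposition \ref{infinity}. So, modulo $\LL^7$, we may compute $[Z(\Gamma)]$ and $[Z(\Gamma')]$ by summing over the vanishing patterns of the six $\gamma_{ij}$ with weight $\theta$. Fix a pattern with $\theta\neq0$. Then $\gamma_{13},\gamma_{24}$ are both zero or both non-zero, and likewise $\gamma_{14},\gamma_{23}$. We show that this pattern contributes equally for the two graphs.

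Suppose first that all $\gamma_{ij}$ vanish. The locus is empty unless there are no edges within $S$. After stratifying the quadruples $(\xi_1,\dots,\xi_4)$, we can move them into $\Lambda_0$ by isometries. The $3(n-4)$ coordinates of the other $z_v$ then occur in only $(n-4)+(2n-16)$ linear forms. There are eight free directions, so the contribution is zero for both graphs.

Otherwise choose $i,j$ with $\gamma_{ij}\neq0$. Call a quadruple degenerate if the projections of its other two vectors to the orthogonal complement of $\xi_i,\xi_j$ span a totally isotropic subspace. As in the proof of Theorem \ref{completion}, we can move $(\xi_i,\xi_j)$ to $(\eta_\infty,\eta_0)$. This splits off a factor $\A^4$ from each stratum, because translations of $M$ extend to isometries of $k^6$ fixing $\eta_\infty$. On the degenerate locus, Lemma \ref{cut} applies to the remaining vectors, with $B$ recording their components along $\eta_0$ and $\eta_\infty$. So this locus is $7$-divisible for both graphs.

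Now take a nondegenerate quadruple over a field $k'$. Choose non-zero $s,t\in k'$ with $\gamma_{24}=s\gamma_{13}$ and $\gamma_{23}=t\gamma_{14}$. The substitution
\[
\tau:(\xi_1,\xi_2,\xi_3,\xi_4)\mapsto(\xi_2,\ st\,\xi_1,\ t\,\xi_4,\ s\,\xi_3)
\]
multiplies every $\gamma_{ij}$ by $st$. It therefore defines a similitude of the quadratic form $Q(\sum t_i\xi_i)$ on $k'^{\,4}$, and preserves the space $N$ of null vectors in the radical of this form. By nondegeneracy, $\dim N\leq1$. The linear relations among the $\xi_i$ form a subspace of $N$, so they are preserved too. Hence $\tau$ induces a similitude of the span of the $\xi_i$.

The map $(y,z)\mapsto(sty,z)$ has the same multiplier. By Witt's extension theorem, valid in all characteristics \cite[Theorem 8.3]{EKM}, $\tau$ thus extends to a similitude of $k'^{\,6}$. Applying it to the vertices of $V_1$ identifies the fibres of $Z(\Gamma)$ and $Z(\Gamma')$ over the quadruple. The result follows from \eqref{Zc}.
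\end{proof}

\subsection{Examples}

\begin{example}
Let $\Delta$ have vertices $ij$ with $i,j\in\{0,1,2\}$, adjacent when they agree in exactly one coordinate. It is primitive, and no two of its triangles share an edge. In $\Delta\backslash00$, the cycle $11,12,22,21$ separates $\{01,02\}$ from $\{10,20\}$. Apply Theorem \ref{reflect} to exchange $12$ and $21$ on the first side, and restore the vertex $00$. Corollary \ref{split} now removes $12$ and then $21$, and each step creates an edge between $11$ and $22$. By Corollary \ref{marked}, $c(\Delta)=0$ in setting (K).

It follows that $\Gamma*\Delta$ has vanishing $c_2$ invariant at all prime powers, for every simple 4-regular $\Gamma$ with a triangle. A triangle disjoint from the chosen one survives the gluing, so the construction can be repeated. Starting from $\Gamma=\Delta$, we obtain infinitely many primitive graphs with $c_2=0$, none of which arises by splitting a triangle.
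\end{example}

\begin{example}
Let $\Gamma$ be primitive with two vertex-disjoint triangles. Gluing $m$ copies in a chain gives a primitive 4-regular graph with invariant $c(\Gamma)^m$. So every tensor power of $T(\Gamma\backslash u)$, and every power of $-c_2(\Gamma\backslash u)$, occurs again in $\phi^4$ theory. This may be compared with the hourglass chains of \cite{SY}, along which the $c_2$ invariant stays constant.
\end{example}

\begin{remark}
The isometries in the proofs of Theorems \ref{reflect} and \ref{twist} are chosen one stratum at a time. This suffices for point counts and virtual Hodge numbers, but not for individual cohomology groups. Do these two operations also preserve $T(G)$?
\end{remark}

\end{document}
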